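\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}

\title{Second order algebraic differential equations with the Painlev\'{e} property and monodromy preserving deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Painlev\'{e} and Gambier classified the second order differential equations without movable branch points that are of first degree in the second derivative.
We remove the restriction on the degree: every algebraic equation of second order without movable branch points is either integrable by linear equations and abelian functions, or birationally equivalent to one of the six Painlev\'{e} equations.
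Among these six, only $P_{\rm VI}$ can govern the monodromy preserving deformation of a Fuchsian system with two accessory parameters, whatever the structure group.
\end{abstract}

\section{Introduction}

This article concerns the differential equations
\begin{equation}\label{Eq:ODE}
	F(t,y,y',y'')=0,
\end{equation}
where $F$ is an irreducible polynomial of arbitrary degree in $y,y',y''$ whose coefficients are meromorphic functions of $t$.
Such an equation has the {\it Painlev\'{e} property} if its solutions have no movable branch points.
The equations $P_{\rm I},\ldots,P_{\rm VI}$ were found by Painlev\'{e} and Gambier \cite{P,Ga} among those of first degree in $y''$.

Two structures attached to these six equations have guided the search for higher order analogues.
One is Okamoto's space of initial conditions \cite{Ok}, which Sasano extended to obtain his system of type $D^{(1)}_{2n+2}$ \cite{Sas}.
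The other is monodromy preserving deformation.
Fuji, Inoue, Shinomiya and Suzuki \cite{FISS} derived the Sasano system from a Fuchsian system, as part of the classification of isomonodromy equations by the number of accessory parameters \cite{Kos,Os,HF}.

Both approaches start from a structure and produce equations with the Painlev\'{e} property.
To our knowledge it has remained open, already in order two, whether this property alone forces such a structure.
Each of the known classifications in order two needs a further hypothesis:
\[\begin{array}{l|l}
	\text{first degree in $y''$}& \text{\cite{P,Ga}}\\\hline
	\text{special families of higher degree}& \text{\cite{Ch,Bu,CoSc,Co}}\\\hline
	\text{autonomous equations}& \text{\cite{GR,Gu}}\\\hline
	\text{phase space assumed to be of Okamoto's kind}& \text{\cite{Sak,STT}}
\end{array}\]

Our first goal is to settle order two without any such hypothesis.
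We prove in Theorem \ref{Thm:Main} that an equation \eqref{Eq:ODE} with the Painlev\'{e} property belongs to one of three integrable classes, or else becomes one of $P_{\rm I},\ldots,P_{\rm VI}$ after a birational transformation and a change of the independent variable.
Hence equations of higher degree define no transcendents beyond those of Painlev\'{e}.
We assume only that the solutions are single-valued over some disc, so movable essential singularities and natural boundaries are allowed from the outset.

The proof studies the poles of the equation, regarded as a vector field on a family of projective surfaces.
After suitable blow-ups, single-valuedness forces all Camacho--Sad indices along the polar divisor to be non-positive.
The polar divisor is then negative semidefinite, and Okamoto's space emerges from the classification of surfaces.

\begin{rem}
The use of reduced singularities and of the index theorem {\rm\cite{CS}} for vector fields with single-valued solutions is due, in the autonomous case, to Brunella {\rm\cite{Br}} and Guillot--Rebelo {\rm\cite{GR,Gu}}.
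Our reduction of singularities is a non-autonomous form of Seidenberg's theorem {\rm\cite{Se}}, proved by the Newton polygon method {\rm(}compare {\rm\cite{Pa})}.
Nef divisors of square zero were analysed by F. Sakai {\rm\cite{FSak}}.
The final identification with the Painlev\'{e} equations rests on {\rm\cite{Ok,Sak,STT}}.
\end{rem}

\begin{rem}
We do not treat equations of order three or more.
Nor do we determine which members of the integrable class {\rm(II)} below have the Painlev\'{e} property.
\end{rem}

Our second goal concerns Fuchsian systems.
For the group $GL_N$, Kostov's list \cite{Kos} shows that two accessory parameters lead only to $P_{\rm VI}$.
Other groups give further moduli spaces of small dimension \cite{BP,Le}.
We prove in Theorem \ref{Thm:Fuchs} that for every reductive group a second order isomonodromy equation is integrable or equivalent to $P_{\rm VI}$.

The plan is the following.
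Section \ref{Sec:PP} defines the Painlev\'{e} property and recalls the theory of spaces of initial conditions.
Section \ref{Sec:Class} states and proves the classification.
Section \ref{Sec:Fuchs} applies it to monodromy preserving deformation.

\section{Painlev\'{e} property}\label{Sec:PP}

We first translate the problem into geometry.

Let $k_0$ be a field of meromorphic functions on a disc which contains $\C(t)$ and is stable under $d/dt$, and let $k$ be its algebraic closure.
Any finitely many elements of $k$ can be regarded as holomorphic functions on a smaller disc $U$.
We shrink $U$ whenever necessary.

A {\it system of order two} is a pair $(L,D)$, where $L$ is a finitely generated extension of $k$ of transcendence degree two and $D$ is a derivation of $L$ extending $d/dt$.
An equation \eqref{Eq:ODE} which involves $y''$ and is irreducible over $k$ defines such a system on the fraction field of $k[y,y',y'']/(F)$.
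Two equations are {\it birationally equivalent} if their systems are isomorphic over $k$.

A {\it model} is a smooth projective surface $S$ over $k$ with function field $L$.
It gives a family $\mathcal{S}\to U$ of complex surfaces $S_t$, on which $D$ is a meromorphic vector field with $Dt=1$.
We say that $D$ is {\it regular} at $p\in S$ if it preserves the local ring at $p$.
For local coordinates $x,y$, this means that $Dx$ and $Dy$ are regular.
The least common denominator $f$ of $Dx$ and $Dy$ is a local equation of an effective divisor $\Pi$, the {\it polar divisor}.
Its components are the {\it polar curves}.
We put
\[
	X=fD.
\]
Then $X(x)$, $X(y)$ and $X(t)=f$ are regular and have no common factor.

\begin{dfn}
The system $(L,D)$ has the {\it Painlev\'{e} property} if, for some disc $U$, the function $t$ is injective on every leaf of $D$ in the complement of the polar divisor in $\mathcal{S}$.
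\end{dfn}

The leaves are the Riemann surfaces of the solutions, so the condition says that the solutions are single-valued.
If $t$ is not injective on one leaf, the same is true for all nearby leaves.
A general leaf meets a given proper subvariety in a discrete set, whose removal does not affect injectivity.
Hence the property can be tested on general solutions, and it does not depend on the model.
In particular, it holds if the general solution is meromorphic on $U$.

In the rest of this section and in the next one, $(L,D)$ has the Painlev\'{e} property.

\begin{lem}\label{Lem:Inv}
On any model, every polar curve $\Delta=\{x=0\}$ is invariant under $X$, that is, $x$ divides $X(x)$.
\end{lem}

\begin{proof}
Let $m\geq1$ be the multiplicity of $\Delta$ in $\Pi$.
If the assertion fails, the integral curve of $X$ through a general point of $\{x=0\}\subset\mathcal{S}$ has $x$ as a local parameter.
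On this curve $t-t_0$ vanishes to order $m+1$, so $t$ is not injective on the punctured curve.
\end{proof}

Since $f$ vanishes on $\Delta$, the derivation $X$ induces a $k$-linear vector field $X_\Delta$ on $\Delta$.
It is not zero, because $X(x),X(y),f$ have no common factor.
A point $p$ of $\Pi$ is {\it singular} if $X(x)$ and $X(y)$ vanish at $p$.
There are finitely many singular points.
At each of them $X$ induces a $k$-linear endomorphism of $\mathfrak{m}_p/\mathfrak{m}_p^2$, called the {\it linear part}.

The next lemma passes from the fibres $S_t$ back to $S$.

\begin{lem}\label{Lem:Desc}
Let $\mathcal{X}\to\Theta$ be a smooth projective family over a complex variety.
If $S_t$ is isomorphic to a fibre of $\mathcal{X}$ for uncountably many $t\in U$, then $S\simeq\mathcal{X}_\tau$ over $k$ for some $\tau\in\Theta(k)$.
\end{lem}

\begin{proof}
The surface $S$ is defined over a finitely generated $\C$-subalgebra $R$ of $k$.
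The induced holomorphic map $U\to\operatorname{Spec}R$ sends only countably many points into any proper closed subset.
The scheme of isomorphisms between the two families over $\operatorname{Spec}R\times\Theta$ is a countable union of schemes of finite type.
By hypothesis one of them dominates $\operatorname{Spec}R$, and so it has a $k$-point over the generic point.
\end{proof}

We shall use the following description of the spaces of initial conditions.
It combines H. Sakai's classification and period map for generalized Halphen surfaces \cite{Sak} with the results of \cite{Ok,STT}.

\begin{thm}\label{Thm:Sakai}
Let $S_0$ be a smooth complex projective rational surface with an effective anticanonical divisor $Y$ such that $Y\cdot Y_i=0$ for every component $Y_i$.
Put $M=S_0\setminus Y$ and assume $\cO(M)=\C$.
Let $\omega$ be a $2$-form with divisor $-Y$, and let $\chi:H_2(M,\Z)\to\C$ be its period map.
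Then $\chi\neq0$, and the following hold.
\begin{enumerate}
\item[\rm(a)]
If $Y$ is reduced, then $\chi$, taken up to a scalar, determines $S_0$ up to countably many possibilities.
\item[\rm(b)]
Otherwise $M$ is the space of initial conditions of a Painlev\'{e} equation at some value of its independent variable $\tau$.
The equation depends on the type of $Y$:
\[\begin{array}{c|c|c|c|c|c}
	D^{(1)}_4& D^{(1)}_5& D^{(1)}_6,D^{(1)}_7,D^{(1)}_8& E^{(1)}_6& E^{(1)}_7& E^{(1)}_8\\\hline
	P_{\rm VI}& P_{\rm V}& P_{\rm III}& P_{\rm IV}& P_{\rm II}& P_{\rm I}
\end{array}\]
Its parameters are determined by $\chi$, taken up to a scalar, up to countably many possibilities.
For fixed parameters, these surfaces form a smooth projective family over the $\tau$-line minus the fixed singular points, and the equation is a regular vector field off the anticanonical divisors.
\end{enumerate}
\end{thm}

\section{Classification}\label{Sec:Class}

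For a complex variety $S_0$, we denote by $\partial$ the derivation on $S_0\otimes k$ which extends $d/dt$ and kills $\C(S_0)$.
The main result is the following.

\begin{thm}\label{Thm:Main}
A system $(L,D)$ of order two with the Painlev\'{e} property is of one of the following types.
\begin{enumerate}
\item[\rm(I)]
It has a model $S_0\otimes k$, where $S_0$ is a complex surface, on which $D=\partial+\sum_ja_j\xi_j$ with $a_j\in k$ and holomorphic vector fields $\xi_j$ on $S_0$.
\item[\rm(II)]
It has a model fibred over a smooth projective curve $B$ by curves of genus at most one, such that $D$ preserves $k(B)$ and is regular on $B$ and on the generic fibre.
\item[\rm(III)]
There are $a\in k$ and a non-constant $\tau\in k$ such that $L=k(y,\eta,dy/d\tau)$, where $\eta^2=y(y-1)(y-\tau)$ and
\begin{equation}\label{Eq:Picard}
	\left(\tau(1-\tau)\frac{d^2}{d\tau^2}+(1-2\tau)\frac{d}{d\tau}-\frac14\right)\int_\infty^{(y,\eta)}\frac{dy}{\eta}=a.
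\end{equation}
\item[\rm(IV)]
There is a non-constant $\tau\in k$ such that $L=k(q,dq/d\tau)$, where $q$ satisfies one of $P_{\rm I},\ldots,P_{\rm VI}$ in the variable $\tau$, with constant parameters.
\end{enumerate}
\end{thm}

The first three types are integrable.
In type (I) a solution is $g(t)s_0$, where $g$ is a path in the algebraic group $\operatorname{Aut}^0(S_0)$ with a given logarithmic derivative.
Such a path is found by linear equations and abelian functions.
Type (II) consists of two successive first order equations of Fuchs and Poincar\'{e}, each of which is trivial, Riccati or elliptic \cite{Mat}.
In type (III), $y$ is an elliptic function of a solution of a linear equation.
The case $a=0$ gives Picard's solutions of $P_{\rm VI}$; see \cite{Man}.

The proof occupies the rest of this section.

\subsection{Reduction of singularities}

We begin by removing the nilpotent linear parts.
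When the support of $\Pi$ has simple normal crossings, we call a point of $\Pi$ a {\it corner} if it lies on two polar curves, and {\it free} otherwise.

\begin{lem}\label{Lem:Red}
There is a model on which the support of $\Pi$ has simple normal crossings and no singular point has a nilpotent linear part.
\end{lem}

\begin{proof}
When a point of $\Pi$ is blown up, the new polar curves lie in the preimage of the old ones.
So we may assume that the support has simple normal crossings, and this persists under further such blow-ups.
Call a singular point {\it bad} if its linear part is nilpotent, and blow up all bad points repeatedly.
If this never stops, there is an infinite sequence of bad points, each infinitely near to the previous one.

Let $p$ be a member of the sequence.
Take coordinates $x,y$ at $p$ such that $f$ is a monomial, and expand
\[
	A=X(x)/x,\qquad B=X(y)/y
\]
in $x$ and $y$.
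Call a later member {\it toric} if it is an intersection point of two components of the total transform of $\{xy=0\}$.

{\it Step 1: only finitely many members are toric.}
A toric point has coordinates $u,v$ which are Laurent monomials in $x,y$.
The weights of $\{u=0\}$ and $\{v=0\}$ span a cone, and along an infinite sequence of toric points these cones shrink to a ray.
Hence eventually one vertex of the joint Newton polygon of $A,B,f$ is minimal on the whole cone.
The corresponding monomial $g$ then divides $A,B,f$, and one of the quotients is a unit.
The derivation $X/g$ sends $u,v,t$ to $uA',vB',f/g$, where $(A',B')$ is obtained from $(A/g,B/g)$ by a unimodular integer matrix.

If $f/g$ is a unit, the point is not on $\Pi$.
Otherwise we may suppose that $A'$ is a unit.
The only possible common factor of $uA',vB',f/g$ is then $u$.
If $u$ is a common factor, the point is not singular.
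If it is not, the linear part has the non-zero eigenvalue $A'(0)$.
So the point is not bad, which proves Step 1.

Let $q$ be the first non-toric member after $p$.
It lies on a single component $E$ of the total transform, which is therefore polar, and $q$ is free.
Put $r=\ord_Ex$ and $s=\ord_Ey$.
These are coprime positive integers, and $q$ is given on $E$ by $z=c$, where $z=y^r/x^s$ and $c\in k^\times$.

{\it Step 2: a decreasing height.}
Suppose that $p$ is free and $f=x^m$.
Define
\[
	h(p)=\min\left\{\ord_yA|_{x=0},\ \ord_yB|_{x=0}\right\}.
\]
This is finite, since $X_\Delta\neq0$ for $\Delta=\{x=0\}$.
It does not depend on the coordinates: the order of $B|_{x=0}$ is that of $X_\Delta$ minus one, and multiplying $x$ by a unit $e$ changes $A|_{x=0}$ by $X_\Delta(e)/e$.
The point $p$ is bad exactly when $h(p)\geq1$.
We shall find a later free member of smaller height, which gives a contradiction.

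If $r=1$, replace $y$ by $y-cx^s$.
This makes $q$ toric and strictly increases $s/r$.
After finitely many such replacements, we have $r>1$ or $s\geq m$.

Let $d=\min\{\ord_EA,\ord_EB\}$.
The monomial $y^{h(p)}$ occurs in $A$ or $B$, so $d\leq s\,h(p)$.
Since $E$ is polar, we also have $d<\ord_Ef=rm$.
Let $u$ be a Laurent monomial of order one along $E$.
Put $X'=X/u^d$, and let $A_E,B_E$ be the restrictions of $A/u^d,B/u^d$ to $E$.
They are Laurent polynomials in $z$, not both zero.

The restrictions of $X'(u)/u$ and $X'(z)/z$ to $E$ are independent linear combinations of $A_E$ and $B_E$, the second being $rB_E-sA_E$.
The latter is not zero, since otherwise $E$ would be non-polar or would violate Lemma \ref{Lem:Inv}.
Thus $X'$ plays the role of $X$ at $q$.
Moreover $X'(c)=(f/u^d)\,dc/dt$ vanishes on $E$.
Using the coordinates $u,z-c$, we obtain
\[
	h(q)\leq\ord_{z=c}A_E\quad\text{if }A_E\neq0,\qquad
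	h(q)\leq\ord_{z=c}B_E-1\quad\text{if }A_E=0.
\]

A monomial $x^iy^j$ contributing to $A_E$ satisfies $ri+sj=d$ and $0\leq j\leq d/s$.
For $B_E$ the range is $-1\leq j\leq d/s$.
So, up to a power of $z$, the polynomials $A_E$ and $B_E$ have degrees at most $d/(rs)$ and $(d/s+1)/r$ respectively.
In both cases $h(q)\leq d/(rs)$.
Therefore $h(q)\leq h(p)/r$ and $h(q)<m/s$.
As $r>1$ or $s\geq m$, it follows that $h(q)<h(p)$.
\end{proof}

\subsection{Eigenvalues at singular points}

Single-valuedness now restricts the eigenvalues of the linear parts.
The essential case is that of a corner.

\begin{lem}\label{Lem:Corner}
At a corner whose linear part is not nilpotent, both eigenvalues are non-zero and their ratio is a negative real number.
\end{lem}

\begin{proof}
Write $X(x)=xA$ and $X(y)=yB$, and let $f$ be a constant multiple of $x^my^n$, where $m,n\geq1$.
The eigenvalues are $\lambda=A(p)$ and $\mu=B(p)$, and we may suppose $\lambda\neq0$.
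Assume that $\mu/\lambda$ is not a negative real number.
We are free to multiply $f$, and hence $X$, by a non-zero constant.

We first construct an integral curve $(t(\sigma),x(\sigma),y(\sigma))$ of $X$, for $\sigma\geq0$, which has $xy\neq0$ and tends to a point $(t_1,0,0)$.

If $\mu\neq0$, choose $t_0$ at which $\mu/\lambda$ is finite and not in $(-\infty,0]$.
Rescale $X$ so that $\lambda(t_0)$ and $\mu(t_0)$ have negative real parts.
For an initial point close to $(t_0,0,0)$, both $x$ and $y$ decay exponentially.
Since $dt/d\sigma=f$, the function $t$ stays near $t_0$ and converges.

If $\mu=0$, write $B|_{x=0}=by^l+O(y^{l+1})$ with $l\geq1$ and $b\in k^\times$.
Choose $t_0$ with $\lambda(t_0)b(t_0)\neq0$, and rescale $X$ so that $\operatorname{Re}\lambda(t_0)<0$.
For $w=y^{-l}$ we have
\begin{equation}\label{Eq:Petal}
	\frac{dw}{d\sigma}=-l\,b(t)+O(y)+O(xw),\qquad \frac{d\log(xw)}{d\sigma}=A-lB.
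\end{equation}
Put $\kappa=-l\,b(t_0)$.
Start at $t_0$, with $w$ a large positive multiple of $\kappa$ and with $xw$ small and non-zero.
As long as $t-t_0$, $y$ and $xw$ are small, $\operatorname{Re}(w/\kappa)$ grows at rate at least $1/2$, while $x$ and $xw$ decay exponentially.
So these quantities remain small for all $\sigma\geq0$, the functions $y$ and $xw$ tend to zero, and $t$ converges.

From now on $\lambda,\mu,b$ denote the values at $t_1$, which is close to $t_0$.
Put $\nu=m\lambda+n\mu$, so that $\operatorname{Re}\nu<0$.
The field $X$ vanishes at the limit point.
Hence, for large $\sigma$, the integral curve is defined at $\sigma+\zeta$ for all $\zeta$ in any fixed complex disc, and it has $xy\neq0$ there.
As $\sigma\to\infty$, we have locally uniformly in $\zeta$
\[
	\frac{x(\sigma+\zeta)}{x(\sigma)}\to e^{\lambda\zeta},\qquad
	\frac{y(\sigma+\zeta)}{y(\sigma)}\to e^{\mu\zeta},\qquad
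	\frac{t(\sigma+\zeta)-t(\sigma)}{f(\sigma)}\to\frac{e^{\nu\zeta}-1}{\nu}.
\]
By Hurwitz's theorem there are $\zeta_\sigma\to2\pi i/\nu$ with $t(\sigma+\zeta_\sigma)=t(\sigma)$.
The Painlev\'{e} property gives
\[
	x(\sigma+\zeta_\sigma)=x(\sigma),\qquad y(\sigma+\zeta_\sigma)=y(\sigma).
\]

If $\mu\neq0$, it follows that $\lambda/\nu$ and $\mu/\nu$ are non-zero integers.
They have opposite signs, because $m\lambda/\nu+n\mu/\nu=1$.
This is impossible, as $\lambda$ and $\mu$ both have negative real parts.
If $\mu=0$, then \eqref{Eq:Petal} shows that $w(\sigma+\zeta_\sigma)-w(\sigma)$ tends to $-2\pi i\,lb/\nu\neq0$, which is also impossible.
\end{proof}

Let $p$ be a singular point on a polar curve $\Delta=\{x=0\}$.
The linear part has the {\it normal} eigenvalue $\lambda=(X(x)/x)(p)$ and the {\it tangential} eigenvalue $\mu$, which is the derivative of $X_\Delta$ at $p$.
When $\mu\neq0$, we define the index $\iota(\Delta,p)=\lambda/\mu$.

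\begin{prop}\label{Prop:Model}
There is a model on which the support of $\Pi$ has simple normal crossings and every singular point $p$ of every polar curve $\Delta$ has $\mu\neq0$.
On this model $\iota(\Delta,p)$ is real and non-positive, and it is negative at the corners.
\end{prop}

\begin{proof}
Start from the model of Lemma \ref{Lem:Red}.
The corners are covered by Lemma \ref{Lem:Corner}.
A free point with $\lambda=0$ has $\mu\neq0$ and index zero.
It remains to treat a free point at which $\lambda\neq0$ and $\rho=\mu/\lambda$ is not a negative real number.
Blow it up, and let $E$ be the exceptional curve.

If the linear part is scalar, the lift of $X$ is divisible by the equation of $E$, and the quotient is everywhere transverse to $E$.
So there is no singular point on $E$.

Otherwise $X$ lifts to a derivation which induces a non-zero vector field on $E$, and $E$ is polar.
In the coordinates $x/y,y$, the new corner has eigenvalues $\lambda-\mu$ and $\mu$.
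By Lemma \ref{Lem:Corner}, $(1-\rho)/\rho$ is a negative real number.
Hence $\rho$ is real and $\rho>1$.
There is exactly one other singular point on $E$.
It is free, with normal eigenvalue $\lambda$ and tangential eigenvalue $\mu-\lambda$.
Repeating the procedure there lowers $\rho$ by one each time, so we reach the scalar case after finitely many steps.
\end{proof}

\subsection{The polar divisor}

We now work on the model of Proposition \ref{Prop:Model} and compute intersection numbers.
Let $\Delta_i$ be the polar curves, $\Pi_{\rm red}$ their sum, $K$ the canonical class, and $\varphi_i$ the number of free singular points on $\Delta_i$.

\begin{lem}\label{Lem:Index}
We have
\begin{equation}\label{Eq:Index}
	\Delta_i^2=\sum_p\iota(\Delta_i,p),\qquad (\Pi-\Pi_{\rm red}-K)\cdot\Delta_i=\varphi_i.
\end{equation}
\end{lem}

\begin{proof}
The first formula is the Camacho--Sad theorem, whose proof carries over as follows.
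For a rational function $x$ of order one along $\Delta=\Delta_i$, let $\psi_x$ be the rational $1$-form on $\Delta$ with $\psi_x(X_\Delta)=(X(x)/x)|_\Delta$.
It does not depend on the choice of $f$.
If $e$ is a unit along $\Delta$, then $\psi_{ex}=\psi_x+d\log(e|_\Delta)$.
If $x$ is a local equation of $\Delta$ at $p$, the residue of $\psi_x$ at $p$ is the index when $p$ is singular, and zero otherwise.
The residue theorem therefore gives
\[
	0=\sum_p\iota(\Delta,p)+(\operatorname{div}x-\Delta)\cdot\Delta=\sum_p\iota(\Delta,p)-\Delta^2.
\]

Next, $X_\Delta$ is a section of $T_\Delta\otimes\cO(\Pi)|_\Delta$ with simple zeros at the singular points.
Let $g$ be the genus of $\Delta$ and $c$ its number of corners.
Then $\Pi\cdot\Delta=2g-2+c+\varphi_i$.
By adjunction, $(K+\Pi_{\rm red})\cdot\Delta=2g-2+c$.
\end{proof}

The two indices at a corner are inverse to each other.
So for a real divisor $Z=\sum z_i\Delta_i$, the first formula in \eqref{Eq:Index} gives
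\begin{equation}\label{Eq:Square}
	Z^2=\sum_{\text{free }p\in\Delta_i}\iota(\Delta_i,p)\,z_i^2
	+\sum_{p\in\Delta_i\cap\Delta_j,\ i<j}\frac{\bigl(\iota(\Delta_i,p)\,z_i+z_j\bigr)^2}{\iota(\Delta_i,p)}\ \leq\ 0.
\end{equation}
Thus the intersection form on the polar curves is negative semidefinite.

\begin{lem}\label{Lem:Contract}
A negative definite connected component $C$ of $\Pi_{\rm red}$ can be contracted to a smooth point.
\end{lem}

\begin{proof}
Contract $(-1)$-curves in $C$ and in its successive images for as long as possible.
Let $\pi:S\to S'$ be the result, and suppose that some curve of $C$ survives.
Every surviving curve $\Gamma$ has $K_{S'}\cdot\Gamma\geq0$.
Write $K=\pi^*K_{S'}+R$ with $R$ exceptional.
Let $\Pi_C$ be the part of $\Pi$ supported on $C$, and put $G=\Pi_C-C-R$.
By \eqref{Eq:Index},
\[
	G\cdot\Delta_i=\varphi_i+\pi^*K_{S'}\cdot\Delta_i\geq0\qquad(\Delta_i\subset C).
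\]
As $C$ is connected and negative definite, either $G=0$ or all coefficients of $G$ on $C$ are negative.
The coefficient of a surviving curve is non-negative, so $G=0$.

Hence $C$ has no free singular point, and all surviving curves are $(-2)$-curves.
These form a configuration of type $A$, $D$ or $E$, so the dual graph of $C$ is a tree.
We can therefore choose $z_i>0$ on $C$ with $\iota(\Delta_i,p)z_i+z_j=0$ at every corner.
Then \eqref{Eq:Square} gives $Z^2=0$, a contradiction.
\end{proof}

Contract all the negative definite components.
The derivation $D$ is regular at their images, since it has no polar curve through them.

If $\Pi$ is now zero, the flow of $D$ identifies all the fibres $S_t$.
By Lemma \ref{Lem:Desc} we have $S\simeq S_0\otimes k$, and $D-\partial$ is a global vector field.
This is type (I).
The same conclusion holds whenever $D$ is regular on some model.

Otherwise, each connected component of $\Pi_{\rm red}$ is semidefinite but not definite.
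Its radical is then spanned by an effective divisor with full support.
Fix one such divisor $Z$.
It is nef, and by \eqref{Eq:Index} it satisfies
\begin{equation}\label{Eq:Z}
	Z\cdot\Delta_i=0\quad\text{for all }i,\qquad Z^2=0,\qquad K\cdot Z=-\sum_iz_i\varphi_i\leq0.
\end{equation}

\subsection{The integrable cases}

We next classify the pairs $(S,Z)$ satisfying \eqref{Eq:Z}.
Here $S\setminus Z$ denotes the complement of the support of $Z$.

Suppose first that $S\setminus Z$ carries a non-constant regular function.
Its divisor of poles has non-negative square and is supported on $Z$, so it is a multiple of $Z$ and has square zero.
The function is therefore a morphism.
Its Stein factorization $S\to B$ has fibres numerically proportional to $Z$.
By \eqref{Eq:Z} they have genus at most one, and all polar curves lie in fibres.
For $g\in k(B)$, the function $Dg$ is regular on a general fibre and hence constant on it.
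Thus $D$ preserves $k(B)$.

If $D$ had a pole on $B$, a general solution on $B$ would have a branch point, as in Lemma \ref{Lem:Inv}.
Away from finitely many points of $B$, the fibration is proper and smooth and $D$ is regular, so paths in leaves can be lifted to $\mathcal{S}$.
This would contradict the Painlev\'{e} property.
So the system is of type (II).

From now on we assume
\begin{equation}\label{Eq:NoFunc}
	\cO(S\setminus Z)=k.
\end{equation}
Then $K\cdot Z=0$, since otherwise $h^0(mZ)$ would be unbounded by the Riemann--Roch theorem.
Contract successively all $(-1)$-curves orthogonal to $Z$.
At each step $Z$ is the pull-back of its image.
So \eqref{Eq:NoFunc}, the equalities $Z^2=K\cdot Z=0$, and the orthogonality of $Z$ to the polar curves are preserved.

We claim that $K+3Z$ is now nef.
If not, the cone theorem gives an extremal rational curve $\Gamma$ with $-3\leq K\cdot\Gamma<0$ and $(K+3Z)\cdot\Gamma<0$.
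Then $Z\cdot\Gamma=0$.
As $\Gamma$ is not proportional to $Z$, the Hodge index theorem gives $\Gamma^2<0$.
So $\Gamma$ is a $(-1)$-curve orthogonal to $Z$, a contradiction.

Since $K+3Z$ is nef and orthogonal to $Z$, the Hodge index theorem shows that $K$ is numerically equivalent to $cZ$ with $c\in\mathbb{Q}$.
If $c\geq0$, then $K$ is nef and $K^2=0$.
On such a surface, a connected nef effective divisor with $Z^2=K\cdot Z=0$ is supported on a fibre of an elliptic fibration \cite[Chapter 7]{Ba}, contrary to \eqref{Eq:NoFunc}.
Hence $c<0$, and $S$ is birationally ruled with $K^2=0$.
So $S$ is either rational or a $\mathbb{P}^1$-bundle over an elliptic curve $E$.

Consider the second case.
Since $-K$ is nef, $S$ is either $\mathbb{P}(\cO\oplus N)$ with $\deg N=0$ or one of the two indecomposable bundles.
If $N$ is torsion, or if the bundle is indecomposable of odd degree, then $S$ has an elliptic fibration with fibres proportional to $K$.
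This again contradicts \eqref{Eq:NoFunc}.

In the two remaining cases, let $M$ be the complement of the sections of square zero.
It is a commutative algebraic group: a non-torsion extension of $E$ by $\mathbb{G}_m$, or the universal extension of $E$ by $\mathbb{G}_a$.
In both cases $\cO(M)=k$ \cite{Bri}, so every regular vector field on $M$ is translation invariant.
Moreover $M$ contains no complete curve, for such a curve would generate an abelian subvariety and split the extension up to isogeny.
A polar curve is orthogonal to the sections of square zero, so it must be one of them.
Thus $D$ is regular on $M$.

For the extension by $\mathbb{G}_m$, decompose $D$ into weight components under $\mathbb{G}_m$.
Those of non-zero weight are $k$-linear vector fields on $M$, and so they vanish.
Hence $D$ is $\mathbb{G}_m$-invariant.
It is then regular on the whole $\mathbb{P}^1$-bundle, and we are in type (I).

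For the universal extension, write $E$ as $\eta^2=y(y-1)(y-\tau)$ with $\tau\in k$.
We have $M_t=H_1(E_t,\C)/H_1(E_t,\Z)$, and the Gauss--Manin connection $\nabla$ induces a regular derivation $D_0$ on $M$ \cite{MM}.
So $D=D_0+\xi$ with $\xi\in\operatorname{Lie}M$.
If $\tau$ is constant, then $D_0=\partial$ and $\xi$ extends to $S$, which gives type (I).

If $\tau$ is not constant, the solutions are the images of the paths $v(t)\in H_1(E_t,\C)$ with $\nabla v=\xi$.
The pairing $u$ of $v$ with $dy/\eta$ is the elliptic integral in \eqref{Eq:Picard}.
The operator in \eqref{Eq:Picard} annihilates the class of $dy/\eta$, so it sends $u$ to an element $a\in k$ determined by $\xi$.
The classes $dy/\eta$ and $\nabla(dy/\eta)$ are independent.
Hence $du/d\tau$, and with it $dy/d\tau$, is an affine coordinate on the general fibre of $M\to E$.
This is type (III).

\subsection{Derivation of the Painlev\'{e} equations}

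It remains to treat a rational surface $S$ on which $-K$ is a positive multiple of $Z$ and \eqref{Eq:NoFunc} holds.

Since $K^2=0$, the Riemann--Roch theorem gives a divisor $Y\in|-K|$.
Suitable multiples of $Y$ and $Z$ are linearly equivalent, so they are equal by \eqref{Eq:NoFunc}.
For the same reason $\Pi$ has no other connected component: such a component would support a divisor of square zero orthogonal to $Z$, hence proportional to $Z$.
Therefore $D$ is regular on $M=S\setminus Y$, and $\cO(M)=k$.
By semicontinuity of $h^0(mY)$, the pair $(S_t,Y_t)$ satisfies the hypotheses of Theorem \ref{Thm:Sakai} for all but countably many $t$.
Let $\omega$ be a $2$-form on $S$ with divisor $-Y$.

\begin{lem}\label{Lem:NoVF}
There is no non-zero regular $k$-linear vector field on $M$.
\end{lem}

\begin{proof}
It suffices to prove this on a fibre $M_t$ as above.
For a vector field $\xi$, put $\psi=\omega(\xi,\cdot)$.
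Then $d\psi$ is a constant multiple of $\omega$.
Since $\omega$ has a non-zero period, $d\psi=0$.
The components of $Y_t$ are independent in $\operatorname{Pic}S_t$, because $M_t$ has no non-constant unit.
As $S_t$ is simply connected, this gives $H^1(M_t,\C)=0$.
By the comparison with algebraic de Rham cohomology, $\psi$ is the differential of a regular function.
So $\psi=0$.
\end{proof}

The Lie derivative of the relative form $\omega$ along $D$ is regular on $M$.
It therefore equals $g\omega$ with $g\in\cO(M)=k$.
A compact $2$-cycle $\gamma$ in $M_t$ can be transported by the flow of $D$ for a short time, and then
\[
	\frac{d}{dt}\int_\gamma\omega=g\int_\gamma\omega.
\]
Hence the period map of $M_t$ is independent of $t$ up to a scalar.

By Theorem \ref{Thm:Sakai}, uncountably many fibres $S_t$ are isomorphic either to one fixed surface, or to members of the family $\mathcal{X}$ attached to one Painlev\'{e} equation with fixed parameters.
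By Lemma \ref{Lem:Desc}, either $S$ is defined over $\C$, or $S\simeq\mathcal{X}_\tau$ with a non-constant $\tau\in k$.
These isomorphisms respect the anticanonical divisors, which are unique.

In the first case $D=\partial$ by Lemma \ref{Lem:NoVF}, and we are in type (I).
In the second case the Painlev\'{e} equation, with $\tau$ regarded as a function of $t$, defines a derivation $D_1$ which extends $d/dt$ and is regular on $M$.
By Lemma \ref{Lem:NoVF}, $D=D_1$.
This is type (IV), and Theorem \ref{Thm:Main} is proved.
\qed

\section{Fuchsian systems}\label{Sec:Fuchs}

We finally apply the classification to monodromy preserving deformation.
Here $k$ is the algebraic closure of $\C(t)$.

Let $G$ be a connected complex reductive group.
Consider a Fuchsian system
\[
	\frac{d\Psi}{dx}=\left(\frac{A}{x-t}+\sum_{j=1}^m\frac{A_j}{x-t_j}\right)\Psi,\qquad A,A_j\in\operatorname{Lie}G,
\]
with fixed distinct points $t_1,\ldots,t_m$.
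Its deformation in $t$ is governed by the Schlesinger system
\begin{equation}\label{Eq:Sch}
	\frac{dA_j}{dt}=\frac{[A,A_j]}{t-t_j},\qquad \frac{dA}{dt}=-\sum_{j=1}^m\frac{[A,A_j]}{t-t_j}.
\end{equation}
Prescribe the adjoint orbits of $A$, of the $A_j$ and of the residue at infinity.
Let $W$ be an irreducible component of the resulting variety of tuples.
The number of accessory parameters is the transcendence degree of $\C(W)^G$.
On the fraction field $L$ of $k\otimes\C(W)^G$, the system \eqref{Eq:Sch} induces a derivation
\begin{equation}\label{Eq:LogD}
	D=\partial+\sum_{j=1}^m\frac{\xi_j}{t-t_j},
\end{equation}
where the $\xi_j$ are derivations of $\C(W)^G$.

\begin{thm}\label{Thm:Fuchs}
If there are two accessory parameters, then $(L,D)$ is of type {\rm(I)}, {\rm(II)} or {\rm(III)}, or it is equivalent to $P_{\rm VI}$ in the sense of {\rm(IV)}.
\end{thm}

\begin{proof}
In a faithful representation of $G$, every local solution of \eqref{Eq:Sch} extends meromorphically to any disc avoiding the $t_j$ \cite{Mal,Miw}.
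So $(L,D)$ has the Painlev\'{e} property.
By Theorem \ref{Thm:Main}, we only need to exclude $P_{\rm I},\ldots,P_{\rm V}$.
The idea is that these have an irregular singularity at $\tau=\infty$, whereas \eqref{Eq:LogD} has only logarithmic poles.

Suppose that one of them occurs.
Take an absolute value on $k$, trivial on $\C$, with $|\tau|>1$.
Extend it to $L$ as the Gauss norm, which is trivial on $\C(W)^G$.
Put $\theta=\tau\,d/d\tau=(\tau/\tau')D$, where $\tau'=d\tau/dt$.
The form $d\tau/\tau$ has a simple pole at the chosen place, so $|\theta g|\leq|g|$ for $g\in k$.
In particular, the coefficients $\theta(t-t_j)/(t-t_j)$ of the $\xi_j$ in $\theta$ have absolute value at most one.
It follows that
\begin{equation}\label{Eq:Bound}
	|\theta g|\leq|g|\qquad(g\in L),
\end{equation}
and that $\theta$ preserves the lattice in $\Omega_{L/k}$ spanned by the differentials of $\C(W)^G$.

Write $\theta^2dq=a_1\,\theta dq+a_0\,dq$.
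Then $|a_0|,|a_1|\leq1$ by Fuchs's criterion \cite[Chapter 6]{Ke}: otherwise $\theta^ndq$ would grow like $\max(|a_1|,|a_0|^{1/2})^n$.

Each of the five equations can be written in the form $\theta^2u=\epsilon\,\theta u+\Phi$; compare \cite{Ta}.
Here $\epsilon=1$ for $P_{\rm I},P_{\rm II},P_{\rm IV}$, $\epsilon=0$ for $P_{\rm III},P_{\rm V}$, and
\[\begin{array}{l|l|l}
	P_{\rm I}& q=u& \Phi=\tau^2(6u^2+\tau)\\
	P_{\rm II}& q=u& \Phi=\tau^2(2u^3+\tau u+\alpha)\\
	P_{\rm III}& q=e^u& \Phi=g=\gamma\tau^2q^2+\alpha\tau q+\beta\tau q^{-1}+\delta\tau^2q^{-2}\\
	P_{\rm IV}& q=u^2& \Phi=\tau^2ug,\quad g=\frac34q^2+2\tau q+\tau^2-\alpha+\frac12\beta q^{-2}\\
	P_{\rm V}& w=\frac{q+1}{q-1}=\cosh u& \Phi=g\sinh u,\quad g=\frac{\alpha}{(w-1)^2}+\frac{\beta}{(w+1)^2}+\gamma\tau+\delta\tau^2w
\end{array}\]
For the types listed in Theorem \ref{Thm:Sakai}, neither $(\alpha,\gamma)$ nor $(\beta,\delta)$ is zero in $P_{\rm III}$, and $\delta\neq0$ in $P_{\rm V}$.

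In each case $du=\phi\,dq$ with $\phi^2\in L$, so that $|\theta\phi/\phi|\leq1$.
The bound on $a_0,a_1$ therefore carries over to the equation $\theta^2du=\epsilon\,\theta du+\Phi_u\,du$, and we get
\[
	|\Phi_u|\leq1.
\]
We compare this with \eqref{Eq:Bound}.

For $P_{\rm I}$ and $P_{\rm II}$, \eqref{Eq:Bound} gives $|\Phi|\leq|u|$.
In $P_{\rm I}$, the bound on $\Phi_u$ gives $|u|<1$, and then $|\Phi|=|\tau|^3>|u|$.
In $P_{\rm II}$, it gives $|6u^2+\tau|<|\tau|$, and then $|\Phi|=|\tau|^3|u|>|u|$.
Both are impossible.

For $P_{\rm III}$ and $P_{\rm IV}$, the two bounds give $|g|\leq1$ and $|qg_q|\leq1$.
But the largest terms of $g$ have absolute value greater than one.
They form a monomial, a binomial, or the quadratic $\frac34q^2+2\tau q+\tau^2$, and none of these has a multiple non-zero root.
So they cannot cancel in both $g$ and $qg_q$.

For $P_{\rm V}$ we have
\[
	(w^2-1)g=\theta^2w-\frac{w(\theta w)^2}{w^2-1},\qquad \Phi_u=wg+(w^2-1)g_w.
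\]
By \eqref{Eq:Bound}, both $|\theta w|$ and $|\theta^2w|$ are at most $\min|w\mp1|$.
Hence $|g|\leq1$.
This forces $|w|\leq1$, and then $|(w^2-1)g_w|\leq1$.
If $|w-1|=|w+1|=1$, the left side of the last inequality equals $|\tau|^2$.
If $|w-1|<1$, then $|g|\leq1$ requires $|\alpha/(w-1)^2|=|\tau|^2$, and the left side again equals $|\tau|^2$.
The case $|w+1|<1$ is the same.
This contradiction completes the proof.
\end{proof}

\begin{rem}
Theorem {\rm\ref{Thm:Main}} also describes the second order reductions of higher order systems.
By {\rm\cite{FISS}} and {\rm\cite{Mal,Miw}}, the general solution of the Sasano system with general parameters is meromorphic away from the fixed singularities.
Multivaluedness is an open condition on initial values and parameters, so all its solutions are single-valued on discs avoiding those singularities.
Hence, for every $n$ and all parameters, a solution which generates a field of transcendence degree two over $k$ defines a system of one of the types {\rm(I)--(IV)}.
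The same holds for the solutions of \eqref{Eq:Sch} in any rank.
\end{rem}

\end{document}
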